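\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\met}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\vol}{\mathfrak{v}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\Net}{\mathscr{N}}
\newcommand{\Alg}{\mathscr{A}}
\newcommand{\Dmin}{\mathscr{D}_{\min}}
\newcommand{\Dmax}{\mathscr{D}_{\max}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Top}{\mathrm{Top}}
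\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}
\title[Dirac operators and obstructions to Ricci bounds]{Dirac operators and obstructions to Ricci curvature bounds on Lipschitz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq 5$ we find a closed Lipschitz manifold on which no Lipschitz Riemannian metric has synthetic Ricci curvature bounded from below by a constant. More precisely, if a closed topological $d$-manifold $M$ carries a noncollapsed $\RCD(K,d)$ structure, then its Kirby--Siebenmann class satisfies
\[
\Sq^1\ks(M)=0 .
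\]
In particular, $M$ is triangulable if $d=5$. If $M$ is spin, then it is $\KO$-orientable, which also excludes certain piecewise linear manifolds.

These obstructions come from index theory. We smooth the almost regular part of $M$ while retaining a lower scalar curvature bound, and we prove that the Dirac operator of the resulting incomplete metric is essentially self-adjoint.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Background}
A lower Ricci bound puts no restriction on the topology of a closed smooth manifold, since every smooth metric has one. Braun and Rigoni \cite{BR} proposed to study such bounds, in the synthetic sense of tamed spaces \cite{ERST}, on \emph{Lipschitz Riemannian manifolds}, or LR manifolds. These are Lipschitz manifolds with a measurable Riemannian metric that is comparable to the Euclidean one in each chart. The class is very large: by Sullivan \cite{Su79}, every topological manifold of dimension $d\neq4$ has a Lipschitz structure. Sufficient conditions for an LR manifold to be tamed are given in \cite{BR}. This leaves a basic question about the scope of the theory.
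\begin{quote}
\emph{Does every closed topological manifold carry a metric whose Ricci curvature is bounded from below?}
\end{quote}

A generous reading of the question asks only for a distance $\met$ which induces the topology and makes $(M,\met,\mathscr H^d)$ an $\RCD(K,d)$ space for some $K\in\R$. Following \cite{DG18}, we call this a \emph{noncollapsed $\RCD$ structure}. Alexandrov metrics and noncollapsed Ricci limits are examples. So are LR metrics tamed by a constant, see Proposition~\ref{P:LR}.

Such structures exist on manifolds which are not even piecewise linear; see Ge and Qian \cite{GQ} for Alexandrov examples. Most of the known regularity theory concerns the almost regular part. It is homeomorphic to a smooth manifold \cite{CC,KM}, and regular points have bi-Lipschitz charts \cite{OAI}. The whole space is a smooth manifold if the injectivity radius is positive \cite{HZ}. These results do not control how the smooth structure degenerates along the singular set, which in general has codimension two. To our knowledge, no closed manifold has been known to lack a noncollapsed $\RCD$ structure.

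\subsubsection*{Topological obstructions}
We answer the question in the negative. Manifolds are assumed to be connected, and $\ks(M)\in H^4(M;\Z/2)$ denotes the Kirby--Siebenmann class.

\begin{theorem}\label{T:ks}
Let $M$ be a closed topological manifold of dimension $d\geq5$ with a noncollapsed $\RCD$ structure. Then $\Sq^1\ks(M)=0$. In particular, $M$ is homeomorphic to a simplicial complex if $d=5$, or more generally if $H_4(M;\Z)$ has no element of order $4$.
\end{theorem}

\begin{corollary}\label{C:main}
For every $d\geq5$ there is a closed $d$-dimensional Lipschitz manifold which has no noncollapsed $\RCD$ structure. In particular, no LR metric on it is tamed by a constant.
\end{corollary}

The class $\ks(M)$ itself need not vanish in Theorem~\ref{T:ks}, by the examples in \cite{GQ}. Nontriangulable closed $5$-manifolds exist by Manolescu \cite{Ma}, and the theorem excludes all of them.

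\subsubsection*{Dirac operators and $\KO$-orientations}
Every closed oriented Lipschitz manifold has a signature operator \cite{Te}. The Dirac operator is more delicate, and Sullivan \cite{Su99} suggested that its existence is tied to smoothness. We show that a lower Ricci bound suffices to produce it, and with it a fundamental class in real $K$-homology.

\begin{theorem}\label{T:KO}
Every closed topological spin manifold of dimension $d\geq5$ with a noncollapsed $\RCD$ structure is $\KO$-orientable. Consequently, for every $d\geq18$ there is a closed piecewise linear $d$-manifold which is not homotopy equivalent to any closed manifold with a noncollapsed $\RCD$ structure.
\end{theorem}

Theorem~\ref{T:ks} follows from a twisted version of this result, Theorem~\ref{T:twisted}.

\subsubsection*{Smoothing with scalar curvature bounds}
The first step of the proof converts the synthetic Ricci bound into a classical scalar curvature bound. Here the space need not be a manifold.

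\begin{theorem}\label{T:smooth}
For every $d\geq3$ and $\eta>0$ there is $\varepsilon>0$ with the following property. Let $M$ be a compact noncollapsed $\RCD(K,d)$ space with $|K|\leq1$, and let $R\subset M$ be the open set of points with volume density greater than $1-\varepsilon$. Then $R$ has a smooth structure and a smooth Riemannian metric $\tilde g$ of finite volume such that
\begin{enumerate}
\item $\scal_{\tilde g}\geq dK-\eta$,
\item $\|f\|_{2d/(d-2)}\leq C_M(\|\nabla f\|_2+\|f\|_2)$ for every $f\in \mathrm C_{\mathrm c}^\infty(R)$, and
\item the algebra $\Alg$ of continuous functions on $M$ which are smooth with bounded gradient on $R$ is dense in $\mathrm C(M)$.
\end{enumerate}
\end{theorem}

For instance, if $K>0$ and all tangent cones are Euclidean, then $M$ is homeomorphic to a closed smooth manifold of positive scalar curvature.

We construct $\tilde g$ by mollifying the metric in harmonic charts. These charts degenerate at small scales, so they have to be chosen afresh on each small ball. If a chart deviates from an isometry by $e$ in mean, the curvature errors are of order $e^{1+\sigma}$ for some $\sigma>0$. Because singularities of codimension two admit no Hardy inequality, these errors cannot be absorbed by the Dirichlet energy alone. Instead we show that they are dominated by a weighted average of the nonnegative defect in Bochner's inequality (Proposition~\ref{P:sum}). A conformal change then moves this surplus of curvature to where it is needed.

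The second step is the essential self-adjointness of the Dirac operator of $(R,\tilde g)$, Theorem~\ref{T:esa}. For conical singularities such results go back to Chou \cite{Ch}. In our setting there are no conical neighborhoods, and tangent cones need not be unique. We consider the closed set on which self-adjointness fails, and blow up near a continuity point of the volume density on this set. All limits are cones. Those whose vertex set has codimension at least three are excluded by a refined Kato inequality. The remaining ones are flat, and are excluded because their angle is less than $2\pi$ and the spin structure bounds around the edge.

Our results concern constant lower bounds and the Hausdorff measure. We do not know whether the obstructions persist for the variable Kato bounds of \cite{BR} or for collapsed $\RCD$ structures. Nor do we know whether every manifold in Theorem~\ref{T:ks} is triangulable.

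\subsubsection*{Organization}
Section~\ref{S:calc} collects the facts about $\RCD$ spaces that we use and relates them to LR manifolds. Theorem~\ref{T:smooth} is proved in Section~\ref{S:smooth}. Section~\ref{S:Dirac} treats the Dirac operator, and Section~\ref{S:top} derives the topological consequences.

\section{Calculus on noncollapsed spaces}\label{S:calc}

Except in Proposition~\ref{P:LR}, $(M,\met,\meas)$ is a compact $\RCD(K,d)$ space with $d\geq3$ and $\meas=\mathscr H^d$. After rescaling we assume $|K|\leq1$. Balls in $M$ are written $\Ball_t(x)$, and $B_t$ is the ball about the origin of $\R^d$. Until the end of Section~\ref{S:smooth}, the positive constants $c$ and $C$ depend only on $d$, unless a subscript indicates otherwise. Repeated indices are summed.

\subsection{Noncollapsed $\RCD$ spaces}

\subsubsection{Volume}
The space $M$ is Ahlfors $d$-regular and satisfies the Bishop--Gromov, Poincar\'e and Sobolev inequalities. The density
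\[
\Theta(x):=\lim_{t\to0}\meas[\Ball_t(x)]/|B_t|\in(0,1]
\]
is lower semicontinuous. Volumes of balls converge under noncollapsed Gromov--Hausdorff convergence, and small balls of almost Euclidean volume are almost Euclidean \cite{DG18}. A noncollapsed $\RCD(0,d)$ space in which $t^{-d}\meas[\Ball_t(x)]$ is constant in $t$ is a metric cone with vertex $x$ \cite{DG16}.

We call a ball \emph{$\delta$-regular} if every ball contained in it is, after rescaling to unit radius, $\delta$-close to $B_1$ in Gromov--Hausdorff distance and in volume.

\subsubsection{Harmonic functions}
Let $\Ball_t=\Ball_t(x)$ be $\delta$-regular, with $t\leq 1$ and $\delta$ small. If $f$ is harmonic on $\Ball_t$, then \cite{Ji}
\begin{equation}\label{E:grad}
\sup_{\Ball_{t/2}}\big(|f|+t|\nabla f|\big)\leq C\fint_{\Ball_t}|f|\d\meas,\qquad \sup_{\Ball_{t/2}}|\nabla f|\leq C\fint_{\Ball_t}|\nabla f|\d\meas .
\end{equation}
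Moreover $|\nabla f|^2\in W^{1,2}_{\mathrm{loc}}$, its Laplacian is a measure, and Bochner's inequality \cite{Gi} reads
\begin{equation}\label{E:Boch}
\mu_f:=\tfrac12\Delta|\nabla f|^2-K|\nabla f|^2\meas\geq|\Hess f|^2\meas .
\end{equation}
For vector-valued $f$ we sum $\mu_f$ over the components. There are cutoff functions with $t|\nabla\chi|+t^2|\Delta\chi|\leq C$ \cite{MN}. Harmonic functions on a limit space are, locally, uniform and strong $W^{1,2}$-limits of harmonic functions on the approximating spaces \cite{AH}. Finally, if $f\in W_0^{1,2}(\Ball_t)$ and $\Delta f$ is a finite measure, then
\begin{equation}\label{E:meas}
\|f\|_{d/(d-1)}+\|\nabla f\|_1\leq Ct\,|\Delta f|[\Ball_t].
\end{equation}
This follows from the Sobolev inequality by testing with truncations of $f$ \cite{BG}.

\subsubsection{Charts}
Put $L:=10^9$.

\begin{definition}
A \emph{chart at $(x,s)$} is a harmonic map $u\colon\Ball_{Ls}(x)\to\R^d$ on a $\delta$-regular ball, with $u(x)=0$. We set
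\[
G_u^{ij}:=\langle\nabla u^i,\nabla u^j\rangle,\qquad h_u:=G_u-I,\qquad J_u:=\sqrt{\det G_u}.
\]
The \emph{excess} and the \emph{mass} of $u$ are
\[
e(u):=s^2+\fint_{\Ball_{Ls}(x)}|h_u|\d\meas,\qquad a(u):=s^d+\mu_u[\Ball_s(x)].
\]
\end{definition}

In every statement about charts, $\delta$ and the excesses of the given charts are assumed to be sufficiently small. We write $\Psi$ for any quantity which tends to zero with them, uniformly in $M$. We often rescale distances to achieve $s=1$. The number $e(u)$ is then left unchanged, and the new curvature bound, again called $K$, satisfies $|K|\leq s^2\leq e(u)$.

The next statement combines the existence of splitting maps with the canonical Reifenberg theorem and the transformation theorem of Cheeger, Jiang and Naber \cite{CJN}. For the $\RCD$ versions see \cite{BNS,HP}.

\begin{proposition}\label{P:charts}
For every $\delta>0$ there is $\varepsilon=\varepsilon(d,\delta)>0$ such that $R:=\{\Theta>1-\varepsilon\}$ carries a continuous function $\rho_0\colon R\to(0,1]$ with the following property.
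\begin{enumerate}
\item If $x\in R$ and $s\leq\rho_0(x)$, then $\Ball_{Ls}(x)\subset R$ and there is a chart at $(x,s)$ of excess at most $\delta$.
\end{enumerate}
Moreover, every chart $u$ at $(x,s)$, rescaled to $s=1$, has the following properties.
\begin{enumerate}[resume]
\item On $\Ball_{L/2}(x)$ it is an open embedding, with $\big||u(y)-u(z)|-\met(y,z)\big|\leq\Psi$ and $|u(y)-u(z)|\geq c\,\met(y,z)^2$.
\item For every $y\in\Ball_{L/2}(x)$ and $t\leq1/10$ there is an affine bijection $T$ such that $T\circ u$ is a chart at $(y,t)$ of excess at most $\Psi$.
\end{enumerate}
\end{proposition}

We write $S:=M\setminus R$. Since $M$ is rectifiable by almost isometric charts \cite{MN,DG18}, the area formula and (ii) give
\begin{equation}\label{E:area}
u_\sharp(J_u\,\meas)=\mathscr L^d\quad\text{on }B_{L/4},
\end{equation}
where $u$ is restricted to $\Ball_{L/2}(x)$.

\subsection{LR manifolds}
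An LR manifold has a volume measure $\vol$, a Dirichlet form and an intrinsic distance $\met$, see \cite{BR}. If it is tamed by $K\vol$ with $K\in\R$, then it satisfies the Bakry--\'Emery condition $\BE(K,\infty)$ \cite{ERST}. The dimension bound turns out to be automatic.

\begin{proposition}\label{P:LR}
If a closed $d$-dimensional LR manifold satisfies $\BE(K,\infty)$, then $\met$ is a noncollapsed $\RCD$ structure on it.
\end{proposition}

\begin{proof}
By \cite{AGS}, $(M,\met,\vol)$ is an $\RCD(K,\infty)$ space whose Cheeger energy is the given form, so the calculus of \cite{Gi} applies. We claim that $T(f):=\Delta f-\tr\Hess f$ vanishes for every test function $f$.

Take test functions $u^1,\dots,u^d$ with Gram matrix $G=(G^{kl})$, and let $(G_{kl})$ be its inverse where it exists. Let $\chi\geq0$ be smooth and compactly supported in the positive definite matrices, and put $\omega:=\chi(G)\sqrt{\det G}\in W^{1,2}\cap L^\infty$. The operator $\operatorname{div}-\tr\nabla$ commutes with multiplication by bounded Sobolev functions. Hence $T(f)=\langle b,\nabla f\rangle$ on $\{\det G>0\}$, where $b:=G_{kl}T(u^k)\nabla u^l$. Note that $\omega b\in L^2$.

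In an oriented Lipschitz chart, let $\mathsf s$ be the sign of $\rmd u^1\wedge\dots\wedge\rmd u^d$, and let $\zeta\geq0$ be Lipschitz with compact support in the chart. Replace the $k$-th factor of this wedge product by $\rmd(\zeta\chi(G)\langle\nabla f,\nabla u^k\rangle)$. The resulting form has integral zero. Summing over $k$ and using $\langle\nabla\log\sqrt{\det G},\nabla f\rangle=G_{kl}\Hess u^k(\nabla f,\nabla u^l)$, we get
\[
\int\mathsf s\,\zeta\omega\,\Delta f\d\vol=-\int\mathsf s\,\langle\nabla(\zeta\omega)-\zeta\omega b,\nabla f\rangle\d\vol .
\]
As $f$ is arbitrary, $\mathsf s\zeta\omega\in W^{1,2}$. Its absolute value is $\zeta\omega$, so its gradient is $\mathsf s\nabla(\zeta\omega)$. The identity now gives $\omega T(f)=0$. Test functions are dense in $W^{1,2}$, so countably many sets $\{\omega>0\}$ cover almost all of $M$. This proves the claim.

It follows that $|\Hess f|^2\geq(\Delta f)^2/d$. The Bochner inequality of \cite{Gi} thus yields $\BE(K,d)$, and hence $\RCD(K,d)$ \cite{EKS,CM}. Since $\vol$ is Ahlfors $d$-regular, it is a constant multiple of $\mathscr H^d$ by \cite{Ho}.
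\end{proof}

\section{Smoothing with scalar curvature bounds}\label{S:smooth}

Put $\sigma:=1/(2d+6)$. For smooth objects on subsets of $\R^d$, the symbol $O(\xi)$ means a bound $C_k\xi$ for every $\mathrm C^k$-norm, after rescaling the relevant chart to $s=1$.

\subsection{Estimates in harmonic charts}
Let $u$ be a chart at $(x,s)$, rescaled to $s=1$. We drop the subscript $u$ and write $e=e(u)$ and $\Ball_t=\Ball_t(x)$.

\subsubsection{A priori bounds}

\begin{lemma}\label{L:apriori}
On $\Ball:=\Ball_{L/10}$ we have $|\nabla u|\leq C$ and
\[
\mu_u[\Ball]+\int_\Ball|\Hess u|\d\meas\leq Ce,\qquad\int_\Ball|h|^2\d\meas\leq Ce^{1+\sigma}.
\]
\end{lemma}

\begin{proof}
By \eqref{E:grad}, $|\nabla u|\leq C$ on $\Ball_{L/2}$. Testing \eqref{E:Boch} with a cutoff function gives $\mu_u[\Ball_{L/2}]\leq Ce$. The matrix of measures $\frac12\Delta G-KG\,\meas$ is positive semidefinite with trace $\mu_u$, so
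\begin{equation}\label{E:Dh}
|\Delta h|\leq C(\mu_u+|K|\meas)\quad\text{on }\Ball_{L/2}.
\end{equation}
Apply \eqref{E:meas} to the difference of $h$ and its harmonic replacement on $\Ball_{L/2}$, and apply \eqref{E:grad} to the replacement. This gives $\|h\|_{d/(d-1)}+\|\nabla h\|_1\leq Ce$ on $\Ball$. As $h$ is bounded, the last assertion follows.

On $\{|h|\leq1/2\}$ the $\nabla u^i$ form a uniformly nondegenerate basis, and the Koszul formula gives $|\Hess u|\leq C|\nabla h|$. The complement of this set has measure at most $Ce$. Since $\int_\Ball|\Hess u|^2\d\meas\leq Ce$, it contributes at most $Ce$ by the Cauchy--Schwarz inequality.
\end{proof}

Fix a smooth radial probability density $\kappa$ on $\R^d$, supported in $B_4$ and positive on $\overline B_3$. Let $\kappa_t:=t^{-d}\kappa(\cdot/t)$.

\begin{lemma}\label{L:approx}
Let $f$ be harmonic on $\Ball_t$, where $1/2\leq t\leq L/10$.
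\begin{enumerate}
\item There is a Euclidean harmonic function $W$ on $B_{t/4}$ with $|W|\leq\sup|f|$ such that, on $\Ball_{t/10}$,
\[
\|f-W\circ u\|_\infty+\|\nabla(f-W\circ u)\|_2\leq Ce^\sigma\sup|f| .
\]
\item There is an affine function $A$ such that, on $\Ball_{t/10}$,
\[
|f-A\circ u|+|\nabla(f-A\circ u)|\leq C\int_{\Ball_t}|\Hess f|\d\meas+Ce\sup|\nabla f| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume $|f|\leq1$. By \eqref{E:grad} and Proposition~\ref{P:charts}, $f\circ u^{-1}$ is $1/2$-H\"older on $B_{t/3}$. Thus $f_\lambda:=\kappa_\lambda*(f\circ u^{-1})$ differs from it by at most $C\lambda^{1/2}$ on $B_{t/4}$. Since $f$ is harmonic and $\Delta(\zeta\circ u)=G^{ij}\partial_{ij}\zeta\circ u$ for smooth $\zeta$, formula \eqref{E:area} gives
\[
|\Delta f_\lambda(p)|=\Big|\int(J\delta^{ij}-G^{ij})\,\partial_{ij}\kappa_\lambda(p-u)\,f\d\meas\Big|\leq C\lambda^{-d-2}e .
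\]
Take $\lambda:=e^{2\sigma}$, so that the right side is $C\lambda$. Let $W$ be the harmonic replacement of $f_\lambda$ on $B_{t/4}$. Then $|f-W\circ u|\leq Ce^\sigma$ on $\Ball_{t/6}$. The gradient bound is Caccioppoli's inequality for $\Delta(f-W\circ u)=-h^{ij}\partial_{ij}W\circ u$.

(ii) The functions $\alpha_i:=\langle\nabla f,\nabla u^i\rangle$ satisfy
\[
|\nabla\alpha_i|\leq C|\Hess f|+|\nabla f||\Hess u|,\qquad|\nabla f-\alpha_i\nabla u^i|\leq C|h||\nabla f| .
\]
Let the linear part of $A$ be the mean of $(\alpha_i)$ on $\Ball_{t/4}$, and let $A(0)=f(x)$. The Poincar\'e inequality and Lemma~\ref{L:apriori} give the asserted bound for the $L^1$-norm of $\nabla(f-A\circ u)$ on $\Ball_{t/4}$. We conclude by \eqref{E:grad}.
\end{proof}

\subsubsection{The mollified metric}
Before rescaling, we define a smooth metric on $B_{10^6s}$ by
\[
g_u:=(I+\bar h_u)^{-1},\qquad\bar h_u(p):=\int\kappa_s(p-u)\,h_uJ_u\d\meas .
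\]
Here and below the integral is taken over $\Ball_{Ls/2}(x)$. Clearly $\bar h_u=O(e)$.

\begin{lemma}\label{L:scal}
We have $\scal_{g_u}(p)=dK+\int\kappa(p-u)\d\mu_u+O(e^{1+\sigma})$.
\end{lemma}

\begin{proof}
Let $\zeta\in \mathrm C_{\mathrm c}^\infty(B_{L/20})$. Harmonicity of $u$ gives $\int G^{ij}\partial_j\zeta\circ u\d\meas=0$, and \eqref{E:area} gives $\int J\,\partial_i\zeta\circ u\d\meas=0$. We subtract, and use $|J-1-\frac12\tr h|\leq C|h|^2$ and Lemma~\ref{L:apriori}. The result is
\begin{equation}\label{E:gauge}
\Big|\int\big(h^{ij}-\tfrac12\delta^{ij}\tr h\big)\,\partial_j\zeta\circ u\;J\d\meas\Big|\leq Ce^{1+\sigma}\sup|\nabla\zeta| .
\end{equation}
Thus $\partial_j\bar h^{ij}=\frac12\partial_i\tr\bar h+O(e^{1+\sigma})$. Linearizing the scalar curvature yields
\[
\scal_{g_u}=\Delta\tr\bar h-\partial_{ij}\bar h^{ij}+O(e^2)=\tfrac12\Delta\tr\bar h+O(e^{1+\sigma}).
\]
On the other hand, since $|K|\leq e$,
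\begin{align*}
\int\kappa(p-u)\d\mu_u&=\int\big[\tfrac12\tr h\;G^{ij}\partial_{ij}\kappa(p-u)-K\tr G\;\kappa(p-u)\big]\d\meas\\
&=\tfrac12\Delta\tr\bar h(p)-dK+O(e^{1+\sigma}).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{L:compare}
Let $v$ be a second chart, at $(x',s')$, with $\met(x,x')\leq10^4$ and $1/2\leq s'\leq2$. Let now $e:=\max\{e(u),e(v)\}$. The following hold on $\Ball_{10^5}$, respectively $B_{10^5}$.
\begin{enumerate}
\item There is a Euclidean isometry $Q$ such that $w:=Q^{-1}\circ v-u$ satisfies $|w|+|\nabla w|\leq Ce$. Moreover $\mu_v[A]\leq2\mu_u[A]+Ce^2$ for every Borel set $A$.
\item If $|s'-1|\leq Ce^\sigma$, there is a Euclidean harmonic map $W=O(e)$ such that $\Phi:=Q\circ(\mathrm{id}+W)$ satisfies
\[
|v-\Phi\circ u|\leq Ce^{1+\sigma},\qquad\Phi^*g_v=g_u+O(e^{1+\sigma}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:apriori} and \ref{L:approx}(ii), there is an affine map $A$ such that $v-A\circ u$ and its gradient are bounded by $Ce$ on $\Ball_{L/300}$. Averaging the Gram matrices shows that the linear part of $A$ is $Ce$-close to an orthogonal matrix. This gives $Q$. All our constructions are equivariant under Euclidean isometries, so we may assume $Q=\mathrm{id}$. Since $f\mapsto\mu_f$ is a nonnegative quadratic form, $\mu_v\leq2\mu_u+2\mu_w$. Testing with a cutoff function gives $\mu_w[\Ball_{10^5}]\leq Ce^2$, and (i) follows.

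Let $W$ be obtained from $w$ by Lemma~\ref{L:approx}(i). Then $|w-W\circ u|\leq Ce^{1+\sigma}$, and $h_v$ differs from $h_u+(DW+DW^{\mathsf T})\circ u$ by at most $Ce^{1+\sigma}$ in $L^1$. By Lemma~\ref{L:apriori},
\[
\bar h_v(p)=\int\kappa(p-u)\,h_vJ_u\d\meas+O(e^{1+\sigma})=\big(\bar h_u+DW+DW^{\mathsf T}\big)(p)+O(e^{1+\sigma}).
\]
In the last step we used \eqref{E:area} and the mean value property of $DW$. Hence $D\Phi\,(I+\bar h_u)\,D\Phi^{\mathsf T}=I+\bar h_v\circ\Phi+O(e^{1+\sigma})$, which proves (ii).
\end{proof}

\subsubsection{Decay of the excess}
By changing the chart we can remove the affine part of $h$. This gives the quadratic rate in the next lemma, which is essential later.

\begin{lemma}\label{L:decay}
Let $u$ be a chart at $(x,s)$, let $\met(x,y)\leq s/100$, and let $\theta\leq1/(100L)$. There is a chart $v$ at $(y,\theta s)$ with
\[
e(v)\leq C\theta^2e(u)+C_\theta\,b,\qquad b:=s^{2-d}a(u)+e(u)^{1+\sigma}.
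\]
\end{lemma}

\begin{proof}
Rescale to $s=1$, and note that $|K|\leq b\leq Ce$. By \eqref{E:Dh} and \eqref{E:meas}, $h$ differs from its harmonic replacement on $\Ball_1$ by at most $Cb$ in $L^1$. The replacement is bounded by $Ce$ on $\Ball_{1/2}$. Lemma~\ref{L:approx}(i) therefore gives a symmetric matrix $H=O(e)$ of Euclidean harmonic functions with
\[
\int_{\Ball_{1/20}}|h-H\circ u|\d\meas\leq Cb .
\]
Let $p:=u(y)$. We use \eqref{E:gauge} with $\zeta=\kappa_{1/400}(\cdot-p)$ and the mean value property to get
\[
\big|\partial_jH^{ij}(p)-\tfrac12\partial_i\tr H(p)\big|\leq Cb .
\]
Let $W$ be the quadratic polynomial map with $W(p)=0$, $DW(p)=-\frac12H(p)$ and
\[
\partial_{jk}W^i=-\tfrac12\big(\partial_jH^{ik}+\partial_kH^{ij}-\partial_iH^{jk}\big)(p).
\]
Then $W=O(e)$ and $|\Delta W|\leq Cb$. Moreover $DW+DW^{\mathsf T}=-H_1$, where $H_1$ is the first order Taylor polynomial of $H$ at $p$.

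The $L^2$-norm of $\Delta(W\circ u)=(\Delta W)\circ u+h^{ij}\partial_{ij}W$ on $\Ball_{1/20}$ is at most $Cb$. So the harmonic replacement $w$ of $W\circ u$ on this ball satisfies $\|\nabla(w-W\circ u)\|_2\leq Cb$. Let $v$ be $u+w$ minus its value at $y$. Then $h_v$ differs from $(H-H_1)\circ u$ by at most $Cb$ in $L^1(\Ball_{1/20})$. Finally, $|H-H_1|\circ u\leq C\theta^2e$ on $\Ball_{L\theta}(y)$.
\end{proof}

\subsection{Summation over scales}
Extend $\min\{\rho_0,\met(\cdot,S)^2\}$ by zero to a function $\rho_1$ on $M$. On $R$ define the positive functions
\[
\rho(x):=\delta\inf_{y\in M}\big[\rho_1(y)+\met(x,y)\big],\qquad r:=\rho^{1+6/\sigma}.
\]
Then $\rho$ is $\delta$-Lipschitz, $\rho\leq\delta\rho_1$, and $(r/\rho)^{\sigma/2}=\rho^3$. The slope of $r$ is at most $Cr^{1/2}$. For small $\delta$, the function $r$ varies by a factor of at most $2$ on each ball $\Ball_{C\rho(x)}(x)$ that occurs below. We will smooth at scale $r$.

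For each $x\in R$ and $s\leq\rho_0(x)$, fix a chart at $(x,s)$ whose excess is at most twice the infimum, and call it \emph{optimal}. Write $r_y:=r(y)$. Let $\Net\subset R$ be a maximal set with $\met(y,y')\geq\min\{r_y,r_{y'}\}/100$ for distinct $y,y'\in\Net$. For $y\in\Net$, let $u_y$ be the optimal chart at $(y,r_y)$, and put
\[
e_y:=e(u_y),\qquad a_y:=a(u_y),\qquad z_y:=r_y^{d-2}e_y^{1+\sigma}.
\]
By Lemma~\ref{L:scal}, $a_y$ measures the surplus of total scalar curvature near $y$, while $z_y$ measures the error.

\begin{proposition}\label{P:sum}
Let $\lambda\in(0,1)$, and let $\delta$ be small depending on $d$ and $\lambda$. Then for every $x\in\Net$ and $r_x\leq t\leq\rho(x)$,
\begin{align}
\sum_{y\in\Net\cap\Ball_t(x)}(a_y+z_y)&\leq C\delta\,t^{d-2}(t/r_x)^{\sigma/2},\label{E:Morrey}\\
r_x^{-d}z_x&\leq\lambda\sum_{y\in\Net\cap\Ball_{\rho(x)}(x)}\frac{r_x^\sigma\,a_y}{(r_x+\met(x,y))^{d+\sigma}}+C\rho(x).\label{E:tail}
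\end{align}
\end{proposition}

\begin{proof}
Write $r=r_x$ and $\rho=\rho(x)$. We use a small number $\theta=\theta(d)$, fixed below. In this proof $C$ is independent of $\theta$, and $\Psi\to0$ as $\delta\to0$ for fixed $\theta$.

Let $s_j:=\theta^{-j}r$, and let $j_*$ be the last index with $s_j\leq\rho/10$. Put $\Net_0:=\Net\cap\Ball_\rho(x)$. For $1\leq j\leq j_*$, let $\Net_j$ be a maximal $s_j/100$-separated subset of $\Ball_\rho(x)$. We regard these sets as disjoint, and define $u_y,e_y,a_y,z_y$ for $y\in\Net_j$ using the optimal chart at $(y,s_j)$. To each $y\in\Net_j$ with $j<j_*$ assign a parent $y'\in\Net_{j+1}$ within distance $s_{j+1}/100$. We then write $y\prec y'$.

If $y\in\Net_j$ lies within distance $2s_{j+1}$ of $y'\in\Net_{j+1}$, then $u_{y'}-u_{y'}(y)$ restricts to a chart at the scale of $y$, with excess at most $C_\theta e_{y'}$. Hence $e_y\leq C_\theta e_{y'}$, and Lemma~\ref{L:compare}(i) compares the two Bochner measures in both directions. Summing, and using $e_{y'}^2\leq\Psi e_{y'}^{1+\sigma}$, we obtain
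\begin{align}
\sum_{y\prec y'}a_y&\leq Ca_{y'}+\Psi z_{y'},\label{E:down}\\
a_{y'}&\leq C\sum_{y\in\Net_j\cap\Ball_{2s_{j+1}}(y')}a_y+\Psi z_{y'}\qquad\text{if }y'\in\Ball_{\rho/2}(x).\label{E:up}
\end{align}
Lemma~\ref{L:decay} gives $e_y\leq C\theta^2e_{y'}+C_\theta s_{j+1}^{2-d}a_{y'}$ for $y\prec y'$. Since $s_{j+1}^{2-d}a_{y'}\leq C\delta$, this implies
\begin{equation}\label{E:zdecay}
z_y\leq C\theta^{d+2\sigma}z_{y'}+\Psi a_{y'}\qquad\text{if }y\prec y'.
\end{equation}

Each point has at most $C\theta^{-d}$ children. For small $\theta$, \eqref{E:down} and \eqref{E:zdecay} thus give
\[
\sum_{y\prec y'}(a_y+z_y)\leq\theta^{-\sigma/2}(a_{y'}+z_{y'}).
\]
Moreover $a_y+z_y\leq C\delta s_j^{d-2}$ on $\Net_j$. Iterating from a level with $s_j$ comparable to $t$ proves \eqref{E:Morrey}. In the same way, the sum of $a_y+z_y$ over any $\Net_j$ is at most $C_\theta\rho^{d-2}(\rho/r)^{\sigma/2}$.

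For \eqref{E:tail} we introduce
\[
w_j(y):=(s_j+\met(x,y))^{-d-\sigma},\qquad A_j:=\sum_{y\in\Net_j}w_j(y)a_y,\qquad Z_j:=\sum_{y\in\Net_j}w_j(y)z_y .
\]
We have $w_{j+1}(y')\leq Cw_j(y)$ if $\met(y,y')\leq2s_{j+1}$. We also have $\theta^d\sum_{y\prec y'}w_j(y)\leq C\theta^{-\sigma}w_{j+1}(y')$, as one sees by treating $\met(x,y')\geq s_{j+1}$ and $\met(x,y')<s_{j+1}$ separately. Hence \eqref{E:up} and \eqref{E:zdecay} give, with $C_1=C_1(d)\geq1$,
\[
A_{j+1}\leq C_1A_j+\Psi Z_{j+1}+b,\qquad Z_j\leq C_1\theta^\sigma Z_{j+1}+\Psi A_{j+1}.
\]
Here $b:=C_\theta\rho^{-2-\sigma}(\rho/r)^{\sigma/2}$ bounds the contribution of the points outside $\Ball_{\rho/2}(x)$, and it also bounds $Z_{j_*}$. Fix $\theta$ so small that $\tau:=2C_1\theta^\sigma\leq1/(2C_1)$. For small $\delta$,
\[
Z_j+\tau\lambda A_{j+1}\leq\tfrac\tau2Z_{j+1}+2\tau\lambda A_{j+1}\leq\tau Z_{j+1}+\lambda A_j+b .
\]
That is, $Z_j-\lambda A_j\leq\tau(Z_{j+1}-\lambda A_{j+1})+b$. It follows that $Z_0\leq\lambda A_0+3b$. Since $r^{-d-\sigma}z_x\leq Z_0$ and $r^\sigma b=C_\theta\rho$, this proves \eqref{E:tail}.
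\end{proof}

\subsection{Construction of the metric}

\subsubsection{Gluing}
For $y\in\Net$, let $\hat e_y$ be the maximum of $e_{y'}$ over $y'\in\Net\cap\Ball_{10^3r_y}(y)$. For such $y'$ we have $|r_{y'}/r_y-1|\leq Cr_y^{1/2}\leq Ce_y^\sigma$. So Lemma~\ref{L:compare}(ii) applies to $u_y$ and $u_{y'}$, and gives a map $\Phi_{y'y}$. We glue along these maps by a standard embedding argument, compare \cite{KL}, keeping track of the error.

\begin{proposition}\label{P:glue}
There are a smooth structure on $R$, smooth coordinates $p_y$ on $\Ball_{20r_y}(y)$ for $y\in\Net$, and a smooth metric $g$ such that $|p_y-u_y|\leq\Psi r_y$ and, in the coordinates $p_y$,
\[
p_{y'}=\Phi_{y'y}+O(\hat e_y^{1+\sigma}),\qquad g=g_{u_y}+O(\hat e_y^{1+\sigma}).
\]
\end{proposition}

\begin{proof}
Fix a cutoff function $\chi\in\mathrm C_{\mathrm c}^\infty(B_3)$ equal to $1$ on $B_2$, and set $\Xi_y(p):=\chi(p/r_y)\,(p,r_y)\in\R^{d+1}$. Define maps into $\ell^2(\Net;\R^{d+1})$ by
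\[
I:=(\Xi_{y'}\circ u_{y'})_{y'}\ \text{ on }R,\qquad I_y:=(\Xi_{y'}\circ\Phi_{y'y})_{y'}\ \text{ on }B_{100r_y}.
\]
The $y'$-component of $I$ is set to zero outside $\Ball_{4r_{y'}}(y')$, and that of $I_y$ is set to zero if $\met(y,y')>200r_y$.

We work near a fixed $y$, rescale to $r_y=1$, and write $\xi:=\hat e_y^{1+\sigma}$. By Lemma~\ref{L:compare}, the map $\Phi_{y''y'}\circ\Phi_{y'y}-\Phi_{y''y}$ is bounded by $C\xi$, and it is harmonic up to $O(\hat e_y^2)$. Hence it is $O(\xi)$. It follows that
\[
|I-I_y\circ u_y|\leq C\xi,\qquad I_y=I_{y'}\circ\Phi_{y'y}+O(\xi)
\]
on overlaps. Each $I_y$ is a uniformly bi-Lipschitz embedding with bounded derivatives. Moreover, if $x\in\Ball_1(y)$ and $|I(x)-I(x')|<1/2$, then $x'\in\Ball_4(y)$, as the $y$-component shows.

Let $\mathscr T$ be the union of the balls of radius $cr(x)$ about the points $I(x)$, with $c$ small. Near $I_y(B_{60})$, let $P_y$ be the nearest point projection onto the image of $I_y$. Let $\Pi_y(\zeta)$ be the orthogonal projection onto the normal space at $P_y(\zeta)$. On overlaps, these objects differ by $O(\xi)$ for different indices. Average them with a partition of unity on $\mathscr T$ having scale invariant derivative bounds. Call the first average $P$, and let $\Pi$ be the spectral projection of the second average for the part of the spectrum near $1$. Set
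\[
N:=\{\zeta\in\mathscr T:\Pi(\zeta)(\zeta-P(\zeta))=0\}.
\]
After applying $\Pi_y$, the defining equation is an $O(\xi)$-perturbation of $\zeta=P_y(\zeta)$. By the implicit function theorem, $N$ is locally a normal graph of size $O(\xi)$ over the image of $I_y$. So $N$ is a smooth manifold with charts $p_y:=I_y^{-1}\circ P_y$ onto $B_{50}$, whose transition maps are $\Phi_{y'y}+O(\xi)$. Averaging the metrics $p_y^*g_{u_y}$ gives $g$, again by Lemma~\ref{L:compare}.

It remains to identify $N$ with $R$. The open embeddings $f_y:=p_y^{-1}\circ u_y$ of $\Ball_{40r_y}(y)$ into $N$ are $\Psi r$-close on overlaps. We use the deformation theorem of Edwards and Kirby \cite{EK}: if $A\subset O\subset\R^d$ with $A$ compact and $O$ open, then an open embedding of $O$ sufficiently close to the inclusion can be modified, within a compact subset of $O$, to an open embedding which is the identity on $A$ and still close to the inclusion.

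Split $\Net$ into $m=m(d)$ classes, in each of which the balls $\Ball_{100r_y}(y)$ are disjoint. Let $O_j(t)$ be the union of the balls $\Ball_{tr_y}(y)$ over the first $j$ classes, and let $t_j:=30-10j/m$. Suppose that $F_j\colon O_j(t_j)\to N$ is an open embedding which is $\Psi r$-close to all $f_y$. For each $y$ in class $j+1$, modify $F_j$ within $\Ball_{35r_y}(y)$ so that it equals $f_y$ on $O_j(t_{j+1})\cap\Ball_{32r_y}(y)$. The required closeness is uniform, because in the rescaled chart $u_y$ the sets $A$ and $O$ can be taken to be unions of cubes from a fixed finite grid. The modified map and these $f_y$ together define an open embedding $F_{j+1}$ of $O_{j+1}(t_{j+1})$. The final map $F_m\colon R\to N$ is onto by a degree argument in each chart.
\end{proof}

Fix a smooth partition of unity $(\chi_y)_{y\in\Net}$ on $R$, with $\chi_y$ supported in $\Ball_{2r_y}(y)$ and $\chi_y=O(1)$. The notation $\Ball_t(x)$ continues to refer to $\met$.

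\begin{lemma}\label{L:analysis}
The metric $g$ has the following properties.
\begin{enumerate}
\item $\vol_g[A]\leq C\meas\big[\bigcup_{x\in A}\Ball_{r(x)}(x)\big]$ for every Borel set $A\subset R$.
\item Every Lipschitz function $f$ on $M$ has an approximation $\hat f\in\Alg$ with $\hat f=f$ on $S$, and $|\hat f-f|\leq Cr\Lip f$ and $|\nabla\hat f|_g\leq C\Lip f$ on $R$.
\item The Sobolev inequality of Theorem~\ref{T:smooth} holds for $g$.
\item For $y\in\Net$ and $r_y\leq t\leq4\rho(y)$ there is $\phi_{y,t}\in\mathrm C_{\mathrm c}^\infty(\Ball_{Ct}(y))$ with
\begin{gather*}
0\leq\phi_{y,t}\leq C(r_y+\met(y,\cdot))^{2-d},\qquad\int|\nabla\phi_{y,t}|_g\d\vol_g\leq Ct,\\
\Delta_g\phi_{y,t}\geq c\,t^{-d}1_{\Ball_t(y)}-r_y^{-d}1_{\Ball_{r_y}(y)}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $p_y$ the metric $g$ is uniformly Euclidean. This gives (i). It also gives (ii), with $\hat f:=\sum_yf(y)\chi_y$ on $R$.

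The rest follows by discretization, as in \cite{CS}. For smooth $f$, let $f_y$ be its $\vol_g$-mean on $\Ball_{r_y}(y)$. Interpolate these numbers by a $\met$-Lipschitz partition of unity at scale $r$, and call the result $\check f$. By the Euclidean Sobolev--Poincar\'e inequality, the $g$-energy of $f$ on $\Ball_{10r_y}(y)$ controls the $\meas$-energy of $\check f$ on $\Ball_{r_y}(y)$. It also controls the squared $L^{2d/(d-2)}$-norms of $f-f_y$ and $\check f-f_y$ on that ball, with respect to $\vol_g$ and $\meas$ respectively. Summing over $y$ transfers the Sobolev and Poincar\'e inequalities from $M$ to $(R,g)$. This proves (iii).

At scales between $r$ and $C\rho$, distances and volumes of balls for $g$ are comparable to those of $M$. So $(R,g)$ is Ahlfors regular and satisfies the Poincar\'e inequality at all scales below $C\rho$, with dimensional constants. Take a smooth domain between $\Ball_{C_2t}(y)$ and $\Ball_{2C_2t}(y)$, with $C_2=C_2(d)$ large. By \cite{St}, its Dirichlet Green function is at most $C\met_g^{2-d}$, and it is at least $ct^{2-d}$ on $\Ball_{2t}(y)^2$. Choose smooth functions with
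\[
0\leq f_1\leq r_y^{-d}1_{\Ball_{r_y}(y)},\qquad\int f_1\d\vol_g\geq c,\qquad 1_{\Ball_t(y)}\leq t^df_2\leq1_{\Ball_{2t}(y)}.
\]
For small $c_0$, the Green potential $\psi$ of $f_1-c_0f_2$ is at least $c_1t^{2-d}$ on $\Ball_{2t}(y)$. Let $F$ be smooth and convex, zero on $(-\infty,c_1t^{2-d}/2]$, and of slope $1$ on $[c_1t^{2-d},\infty)$. Then $\phi_{y,t}:=F(\psi)$ has compact support and $\Delta_g\phi_{y,t}\geq c_0f_2-f_1$. The gradient bound follows as in \eqref{E:meas}.
\end{proof}

\subsubsection{Conformal correction}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
Define two functions on $R$ by
\[
\mathsf a:=\sum_{y\in\Net}r_y^{-d}a_y\,1_{\Ball_{r_y}(y)},\qquad\mathsf b:=\sum_{y\in\Net}\frac{r_y^\sigma\,a_y}{(r_y+\met(y,\cdot))^{d+\sigma}}\,1_{\Ball_{2\rho(y)}(y)}.
\]
By Lemma~\ref{L:scal} and Proposition~\ref{P:glue}, on $\Ball_{r_y}(y)$ we have
\[
\scal_g\geq dK+c\,(r_y^{-d}a_y-1)-Cr_y^{-2}\hat e_y^{1+\sigma}.
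\]
The bracket is nonnegative, so we may replace $c$ by $\gamma:=\min\{c,\eta/2\}$. At a given point, choose the $y$ giving the largest term of $\mathsf a$, and estimate the error by \eqref{E:tail}. This yields
\begin{equation}\label{E:scalg}
\scal_g\geq dK-\gamma+c\gamma\,\mathsf a-C\lambda\,\mathsf b-C\rho .
\end{equation}
Now consider the locally finite sum
\[
\phi:=\sum_{y\in\Net}\sum_ta_y\,(r_y/t)^\sigma\,\phi_{y,t},
\]
where $t$ runs through the numbers $r_y,2r_y,4r_y,\dots$ not exceeding $4\rho(y)$. Lemma~\ref{L:analysis}(iv) gives $\Delta_g\phi\geq c\,\mathsf b-C\mathsf a$. By a covering argument, \eqref{E:Morrey} extends to all centers and to $t\leq C\rho$. Applying it on dyadic annuli, we find
\[
0\leq\phi(x)\leq C\sum_{y\in\Net\cap\Ball_{C\rho(x)}(x)}\frac{r_y^\sigma\,a_y}{(r_y+\met(x,y))^{d-2+\sigma}}\leq C\delta .
\]
Set $U:=1-\Lambda\phi$ and $\tilde g:=U^{4/(d-2)}g$, with $\Lambda\in(0,1)$. Then $1-C\delta\leq U\leq1$ and
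\[
U^{(d+2)/(d-2)}\scal_{\tilde g}=U\scal_g+\tfrac{4(d-1)}{d-2}\Lambda\,\Delta_g\phi .
\]
Choose $\Lambda$ small compared to $\gamma$, then $\lambda$ small compared to $\Lambda$, and finally $\delta$ small. By \eqref{E:scalg}, the terms containing $\mathsf a$ and $\mathsf b$ have nonnegative coefficients, and $\scal_{\tilde g}\geq dK-\eta$.

Finite volume and the Sobolev inequality follow from Lemma~\ref{L:analysis}. The algebra $\Alg$ contains $\mathrm C_{\mathrm c}^\infty(R)$ and all functions $\hat f$. So it separates points, and is dense in $\mathrm C(M)$.
\end{proof}

For later use we record that, for every $x\in R$,
\begin{equation}\label{E:L1}
\fint_{\Ball_{\rho(x)}(x)}\Big[\sum_{y\in\Net}\frac{\hat e_y}{r_y}1_{\Ball_{r_y}(y)}+\frac\phi\rho+|\nabla\phi|_g\Big]\d\vol_g\leq C .
\end{equation}
Indeed, by \eqref{E:Morrey} the mean of $\hat e_y^{1+\sigma}$ is at most $C(r/\rho)^{2-\sigma/2}$, so the mean of $\hat e_y$ is at most $C(r/\rho)^{3/2}\leq Cr$. By Lemma~\ref{L:analysis}(iv) and \eqref{E:Morrey}, the other two terms contribute at most $C\rho^{1-d}(r/\rho)^\sigma\sum a_y\leq C\rho^2$.

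\subsection{Convergence to flat cones}
For $b\in(0,1)$, let $Y_b$ be the product of $\R^{d-2}$ and the flat cone of angle $2\pi b$. It has coordinates $(\mathsf x,\varrho,\vartheta)$ with $\vartheta\in\R/2\pi b\Z$. We identify $Y_b$ with $\R^d$ by the harmonic homeomorphism $(\mathsf x,\varrho^{1/b}\mathrm e^{\rmi\vartheta/b})$. Let $G_\infty$ be the co-metric on $\{\varrho>0\}$ in these coordinates, and let $O_k:=\{|\mathsf x|<k,\ 1/k<\varrho<k\}$.

\begin{proposition}\label{P:cone}
Suppose that $x_i\in S$, $t_i\to0$ and $(M,\met/t_i,x_i)\to(Y_b,0)$. There are continuous maps $\bar v_i$ into $Y_b$, defined on balls about $x_i$ whose rescaled radii tend to infinity, which converge uniformly to the identity and have the following properties for each $k\geq 2$ and large $i$.
\begin{enumerate}
\item The set $\bar v_i^{-1}(O_k)$ lies in $R$ and is mapped diffeomorphically onto $O_k$.
\item Let $G_i$ be the co-metric of $t_i^{-2}\tilde g$ in these coordinates. Then $G_i\to G_\infty$ in measure, and $|\nabla G_i|$ is bounded in $L^1$ and uniformly integrable. Here measure and gradient refer to $t_i^{-2}\tilde g$.
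\end{enumerate}
\end{proposition}

\begin{proof}
For a continuous function $f$, put $\bar f:=f$ on $S$ and
\[
\bar f:=\sum_y\chi_y\,\big(\kappa_{r_y}*(f\circ u_y^{-1})\big)\circ p_y\quad\text{on }R .
\]
This operation is linear and preserves constants. Convolution with $\kappa$ preserves affine functions. Both $(u_y,u_{y'})$ and $(p_y,p_{y'})$ are related by the same isometry up to errors of order $\hat e_y$. Hence, for every affine $A$ and after rescaling to $r_y=1$,
\begin{equation}\label{E:transfer}
\bar f=A\circ p_y+O\Big(\sup_{\Ball_{20}(y)}|f-A\circ u_y|+\hat e_y|\nabla A|\Big)\quad\text{on }\Ball_1(y).
\end{equation}

Now rescale by $t_i^{-1}$. On bounded sets $\rho\to0$ in the new units, because $\rho\leq\met(\cdot,S)^2$ originally. Let $v_i$ be harmonic maps converging to the coordinates of $Y_b$, on balls whose radii tend to infinity slowly, and let $\bar v_i$ be as above. Then $\bar v_i-v_i\to0$ uniformly. By volume convergence, the preimage of each $O_k$ eventually lies in $R$.

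Near each point of $\{\varrho>0\}$, an affine image of $v_i$ is eventually a chart of arbitrarily small excess at some fixed small scale. By Proposition~\ref{P:charts}(ii) and uniform convergence, $v_i$ is a homeomorphism over $O_{k+1}$. By Proposition~\ref{P:charts}(iii), for each relevant $y\in\Net$ some $T\circ v_i$ is a chart of excess $\Psi$ at $(y,r_y)$. Lemma~\ref{L:compare}(i) and \eqref{E:transfer} show that $T\circ\bar v_i$ is $\mathrm C^1$-close to an isometric image of $p_y$. So $\bar v_i$ is a local diffeomorphism there. The local homeomorphism $\bar v_i\circ v_i^{-1}$ of the connected set $O_{k+1}$ is close to the identity. By a degree argument it attains each value in $O_k$ exactly once. This proves (i).

By Lemma~\ref{L:approx}(ii) and \eqref{E:transfer}, on $\Ball_{r_y}(y)$ we have $|\nabla\bar v_i|_g\leq C_k$ and
\[
|\Hess_g\bar v_i|\leq C_k\beta_y,\qquad\beta_y:=\fint_{\Ball_{10^3r_y}(y)}|\Hess v_i|\d\meas+\frac{\hat e_y}{r_y}.
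\]
Here $C_k$ may also depend on $b$. By the same estimates, the $g$-Gram matrix of $\bar v_i$ differs from the mean of $G_{v_i}$ on that ball by at most $C_kr_y\beta_y$. As a function of the location, the first term of $\beta_y$ is bounded in $L^2$ by \eqref{E:Boch}. The second term tends to zero in $L^1$ by \eqref{E:L1}, since rescaling multiplies it by $t_i$. For the same reason $1-U$ and $\nabla U$ tend to zero in $L^1$. Finally, $G_{v_i}-G_\infty\circ v_i\to0$ in $L^1$ by strong convergence. This proves (ii).
\end{proof}

\section{The Dirac operator}\label{S:Dirac}

From now on $M$ is also a closed topological manifold of dimension $d\geq5$, with tangent microbundle $TM$. The set $R$ carries the metric $\tilde g$ constructed for $\eta=1$. Gradients, Laplacians and integrals refer to $\tilde g$, and constants may depend on all fixed data. Parts (i) and (ii) of Lemma~\ref{L:analysis} hold for $\tilde g$ as well.

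\subsection{Setting and main result}
Let $V\subset M$ be open, and let $E$ be a real vector bundle of rank $n$ over a neighborhood of $\overline V$. Assume that $TM\oplus E$ has a spin structure over $V$. Since $\Top/\mathrm O$ is $2$-connected, this induces a spin structure on the vector bundle $TR\oplus E$ over $R\cap V$.

By density, we may realize $E$ as the image of a projection matrix with entries in $\Alg$. The induced connection has bounded curvature. Near each point of $V$, including points of $S$, the bundle $E$ has an orthonormal frame with bounded connection form. Let $D=\sum_{j=1}^de_j\cdot\nabla_{e_j}$ be the Dirac operator on the $\Cl_{d+n}$-linear spinor bundle of $TR\oplus E$, which we complexify in this section. By the Lichnerowicz formula \cite{LM} and Theorem~\ref{T:smooth},
\begin{equation}\label{E:Lich}
D^2=\nabla^*\nabla+\mathscr R,\qquad\mathscr R\geq-C .
\end{equation}
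Let $\Dmax$ be the space of $\psi\in L^2$ with $D\psi\in L^2$ on $R\cap V$. Let $\Dmin$ be the closure of the compactly supported smooth sections in the graph norm. By \eqref{E:Lich}, $\psi\in\Dmin$ implies $\nabla\psi\in L^2$ and $|\psi|\in W_0^{1,2}(R)$.

\begin{theorem}\label{T:esa}
If $\chi\in\Alg$ has compact support in $V$, then $\chi\,\Dmax\subset\Dmin$. In particular, $D$ is essentially self-adjoint if $V=M$.
\end{theorem}

Let $\Sigma$ be the set of points of $V$ having no neighborhood such that the assertion holds for all $\chi$ supported in it. It is closed in $V$, and $\Sigma\subset S$ by elliptic regularity. By a partition of unity, the assertion holds whenever the support of $\chi$ avoids $\Sigma$. For the rest of this section we suppose that $\Sigma\neq\emptyset$, and we put
\[
\ell:=\met(\cdot,\Sigma).
\]
Since $r\leq\delta\ell$, Lemma~\ref{L:analysis}(ii) provides cutoff functions $\chi_\tau\in\Alg$ with $\chi_\tau=0$ on $\{\ell\leq\tau\}$, $\chi_\tau=1$ on $\{\ell\geq2\tau\}$ and $|\nabla\chi_\tau|\leq C/\tau$.

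We use a simple form of the refined Kato inequality, compare \cite{CGH}. Suppose that $D\psi=-\rmi\psi$ on an open set. With $e_1$ parallel to $\nabla|\psi|$, we have
\[
\big|\nabla|\psi|\big|^2\leq|\nabla_{e_1}\psi|^2\leq d\,\Big(|\psi|^2+\sum_{j>1}|\nabla_{e_j}\psi|^2\Big).
\]
Together with \eqref{E:Lich} this gives $|\psi|\Delta|\psi|\geq d^{-1}|\nabla|\psi||^2-C|\psi|^2$. Hence, in the sense of distributions,
\begin{equation}\label{E:Kato}
\Delta|\psi|^{1-1/d}\geq-C|\psi|^{1-1/d},\qquad\Delta|\psi|\geq-C|\psi| .
\end{equation}
Let in addition $\psi\in\Dmax$, and let the equation hold on $\Ball_t(z)\subset V\setminus\Sigma$, where $z\in R$ and $\met(z,S)/2\leq t\leq1$. Then $\chi|\psi|\in W_0^{1,2}(R)$ for cutoff functions supported in this ball. Moser iteration gives
\begin{equation}\label{E:mean}
|\psi(z)|^2\leq Ct^{-d}\int_{\Ball_t(z)}|\psi|^2 .
\end{equation}

\subsection{Blow-up analysis}
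The function $\Theta$ is lower semicontinuous and $\Sigma$ is locally compact. By Baire's theorem, $\Theta|_\Sigma$ has a point of continuity $x_0$.

\begin{lemma}\label{L:blow}
Let $x_i\in\Sigma$ with $x_i\to x_0$, and let $t_i\to0$. A subsequence of $(M,\met/t_i,x_i)$ converges to a cone $Y=\R^m\times C(Z)$, and all limit points of $\Sigma$ lie in the vertex set $\R^m\times\{o\}$. Either $m\leq d-3$, or $Y=Y_b$ with $b<1$. Moreover, within a neighborhood of $x_0$ the set $\{\ell\leq\tau\}$ has volume at most $C\tau^{7/4}$.
\end{lemma}

\begin{proof}
Fix $s>0$. By the Bishop--Gromov inequality, the volume ratio of $\Ball_{st_i}(x_i)$ is at most $\Theta(x_i)+o(1)$. Comparison with small fixed balls about $x_0$ shows that it is at least $\Theta(x_0)-o(1)$. So it converges to $\Theta(x_0)$. The same holds for any other sequence in $\Sigma$ tending to $x_0$. Thus $Y$ is a metric cone at every limit point of $\Sigma$. By cone splitting \cite{CJN}, its vertices form the Euclidean factor of a decomposition $\R^m\times C(Z)$.

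Since $\Theta(x_0)<1$, we have $m<d$. As a closed manifold, $M$ has no boundary in the sense of \cite{DG18}, and this property passes to noncollapsed limits; both facts are proved in \cite{BNS}. Hence $m\neq d-1$. If $m=d-2$, then $Z$ is a circle, of length $2\pi\Theta(x_0)$.

By compactness, the following holds for each $\theta>0$. If $x\in\Sigma$ is close to $x_0$ and $s$ is small, then $\Sigma\cap\Ball_s(x)$ is covered by $C(d)\theta^{2-d}$ balls of radius $\theta s$ centered on $\Sigma$. We choose $\theta$ with $C(d)\leq\theta^{-1/4}$, iterate, and apply Lemma~\ref{L:analysis}(i).
\end{proof}

\begin{lemma}\label{L:Liouville}
Let $b<1$, and let $\psi$ be a harmonic spinor on $\{\varrho>0\}\subset Y_b$ for the spin structure which extends over $\R^d$. If $|\psi|\leq\max\{\varrho^{-1},\varrho^{-1/4}\}$, then $\psi=0$.
\end{lemma}

\begin{proof}
In the polar frame, the components of $\psi$ are antiperiodic in $\vartheta$, and the equation reads
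\[
\partial_\varrho\psi+\frac{\psi}{2\varrho}=\frac{A\psi}{\varrho}+B\psi,\qquad A:=e_\varrho\cdot e_\vartheta\cdot\partial_\vartheta,\quad B:=e_\varrho\cdot D_{\mathsf x}.
\]
The operators $A$ and $B$ anticommute, and $A$ has spectrum $(\Z+\frac12)/b$. By convolving in $\mathsf x$ and taking a Fourier mode in $\vartheta$, we may assume that all $\mathsf x$-derivatives of $\psi$ obey the given bound up to constants, and that $\psi=\psi_++\psi_-$ with $A\psi_\pm=\pm\lambda\psi_\pm$. Here $\lambda\geq1/(2b)>1/2$. Then
\[
\partial_\varrho\big(\varrho^{1/2\mp\lambda}\psi_\pm\big)=\varrho^{1/2\mp\lambda}B\psi_\mp .
\]
Since $\lambda>1/2$, we have $\varrho^{1/2+\lambda}\psi_-\to0$ as $\varrho\to0$. Integrating from $0$ shows that $\psi_-$ and its $\mathsf x$-derivatives are bounded. Integrating the other equation from $1$ then shows that $\psi_+$ is bounded.

Thus $|\psi|$ is bounded and subharmonic on $\{\varrho>0\}$. The edge has zero capacity, so $|\psi|$ is subharmonic on $Y_b$. Its averages over large balls tend to zero, and therefore $\psi=0$.
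\end{proof}

\begin{proposition}\label{P:improve}
There are $\Lambda\geq2$ and a neighborhood $V_0$ of $x_0$ with the following property. Let $z\in V_0\cap R$, $t:=\ell(z)$ and $\psi\in\Dmax$. If
\[
D\psi=-\rmi\psi,\qquad|\psi|\leq\max\{t/\ell,(t/\ell)^{1/4}\}\qquad\text{on }\Ball_{\Lambda t}(z)\cap R,
\]
then $|\psi(z)|\leq1/2$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $\psi_i$ with $z_i\to x_0$, $\Lambda_i\to\infty$ and $\Lambda_it_i\to0$. Let $x_i\in\Sigma$ be nearest to $z_i$. Rescale by $t_i^{-1}$, and pass to a limit $Y$ as in Lemma~\ref{L:blow}. Let $\varrho$ be the distance to the vertex set. The limit of $\ell$ is at least $\varrho$. By \eqref{E:mean}, it suffices to prove that $\psi_i\to0$ in measure on $\Ball_{1/2}(z_i)$ along a subsequence, since $|\psi_i|\leq2$ there.

\emph{Case 1: $m\leq d-3$.} Put $f_i:=|\psi_i|^{1-1/d}$, $p:=1+1/d$ and $q:=1-d^{-2}$, so that $f_i^p=|\psi_i|^q$. For $k\geq0$ and $s\geq1$ let
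\[
J(k,s):=\sup_{\tau>0}\,\limsup_{i\to\infty}\int_{\Ball_s(x_i)\cap\{\ell>\tau\}}(f_i-k)_+^p .
\]
Volume convergence and Lemma~\ref{L:analysis}(i) bound $J(0,s)$ by $C$ times the integral of $\varrho^{-q}+\varrho^{-q/4}$ over a ball of radius $2s$ in $Y$. Hence $J(0,s)\leq Cs^{d-q/4}$. Since $m\leq d-3$, the same argument gives
\[
\limsup_{i\to\infty}\int_{\Ball_s(x_i)}|\nabla\chi_\tau|^2f_i^p\leq C_s\,\tau^{-2-q+3},
\]
which tends to zero with $\tau$.

Let $0\leq k<k'$ and $1\leq s'<s$. Let $\chi$ be the product of $\chi_\tau$ and a cutoff function between $\Ball_{s'}(x_i)$ and $\Ball_s(x_i)$. Its support avoids $\Sigma$, so $\chi(f_i-k')_+\in W_0^{1,2}(R)$. By \eqref{E:Kato}, $\Delta f_i\geq-Ct_i^2f_i$. Since $p>1$, the Caccioppoli and Sobolev inequalities give
\[
\big\|\chi\,(f_i-k')_+^{p/2}\big\|_{2d/(d-2)}^2\leq C\int|\nabla\chi|^2(f_i-k')_+^p+o(1).
\]
Apply H\"older's and Chebyshev's inequalities, let $i\to\infty$, and then let $\tau\to0$. We obtain
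\[
J(k',s')\leq C(s-s')^{-2}(k'-k)^{-2p/d}J(k,s)^{1+2/d}.
\]
By De Giorgi's iteration, $J(k,s)=0$ whenever $k^p\geq Cs^{-d}J(0,2s)$. Letting $s\to\infty$ shows that $J(k,2)=0$ for every $k>0$, as required.

\emph{Case 2: $Y=Y_b$.} We use the coordinates $\bar v_i$ of Proposition~\ref{P:cone}, and a frame of $E$ near $x_0$ with bounded connection form. This frame gives $TM$ a spin structure near $x_0$.

We first identify the induced spin structure on $O_k$. The map $\mathsf x\circ\bar v_i$ is a submersion near the circle $\bar v_i^{-1}(\{\mathsf x=0,\varrho=1\})$. By topological transversality \cite[Essay III]{KS}, we can make it transverse to $0$ by a small perturbation supported in $\{\varrho\circ\bar v_i<3/4\}$. The circle then bounds a compact surface in $M$ whose normal microbundle is trivialized compatibly with $\rmd\mathsf x$. This surface inherits a spin structure. So the circle has the bounding spin structure, which means that the spin structure of $O_k$ extends over $\R^d$. In particular, the Gram--Schmidt frame of the coordinates trivializes the spinor bundle over $O_k$.

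In this trivialization,
\begin{equation}\label{E:Dloc}
D=\alpha^j(G_i)\,\partial_j+\beta(G_i)\,\partial G_i+o(1)
\end{equation}
wherever $G_i$ is close to $G_\infty$, with universal smooth functions $\alpha^j$ and $\beta$. Let $\zeta_i:=\zeta(|G_i-G_\infty|)$, where the cutoff function $\zeta$ equals $1$ near $0$ and has small support. On $\{\zeta_i\neq0\}$ the metrics are uniformly Euclidean. By Proposition~\ref{P:cone}(ii), $\zeta_i\to1$ in measure and $\partial\zeta_i\to0$ in $L^1$. It follows that $\zeta_i\,\partial G_i\rightharpoonup\partial G_\infty$ weakly in $L^1(O_k)$.

On $O_k$ the spinors $\psi_i$ are bounded, and $\nabla\psi_i$ is bounded in $L^2$ by \eqref{E:Lich}. Thus $\zeta_i^2\psi_i$ is bounded in $L^\infty\cap W^{1,1}$ and has uniformly integrable derivatives. A subsequence converges to some $\psi$, almost everywhere and weakly in $W^{1,1}$. Also $D(\zeta_i^2\psi_i)\to0$ in $L^1$. In each term of \eqref{E:Dloc} applied to $\zeta_i^2\psi_i$, one factor converges weakly in $L^1$, while the others are bounded and converge in measure. Hence $\psi$ is harmonic on $O_k$.

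A diagonal argument in $k$ gives a spinor as in Lemma~\ref{L:Liouville}, so $\psi=0$. The part of $\Ball_{1/2}(z_i)$ outside $\bar v_i^{-1}(O_k)$ has arbitrarily small volume when $k$ and then $i$ are large. Therefore $\psi_i\to0$ in measure on $\Ball_{1/2}(z_i)$.
\end{proof}

\subsection{Local essential self-adjointness}

\begin{proof}[Proof of Theorem~\ref{T:esa}]
Let $H$ be the nonnegative self-adjoint operator with quadratic form $\|D\phi\|_2^2$ and form domain $\Dmin$. On $\Dmax$ consider the boundary form
\[
\omega(\psi,\psi'):=\langle D\psi,\psi'\rangle-\langle\psi,D\psi'\rangle .
\]
It vanishes if one argument lies in $\Dmin$, and $\omega(\chi\psi,\psi')=\omega(\psi,\chi\psi')$ for real $\chi\in\Alg$. Set
\[
\mathscr E:=\{(D-\rmi)(H+1)^{-1}f: f\in\mathrm C_{\mathrm c}^\infty\}\subset\Dmax .
\]
We claim that
\begin{equation}\label{E:crit}
\psi'\in\Dmax\ \text{ and }\ \omega(\mathscr E,\psi')=0\quad\Longrightarrow\quad\psi'\in\Dmin .
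\end{equation}
Indeed, the hypothesis says that $\langle H\phi,\psi'\rangle=\langle D\phi,D\psi'\rangle$ for all $\phi$ in a core of $H$. Hence $|\langle H\phi,\psi'\rangle|\leq C\|H^{1/2}\phi\|_2$ on the domain of $H$. By the spectral theorem, $\psi'$ lies in the form domain.

Fix $s_0>0$ so small that $\Ball_{4s_0}(x_0)$ lies in $V_0$ and in the neighborhood from Lemma~\ref{L:blow}. Let $\psi=(D-\rmi)\phi\in\mathscr E$, with $\phi=(H+1)^{-1}f$. We show that
\begin{equation}\label{E:quarter}
|\psi|\leq C_f\,\ell^{-1/4}\quad\text{on }\Ball_{s_0}(x_0)\cap R .
\end{equation}
We have $|\phi|\in W_0^{1,2}(R\cap V)$ and $\Delta|\phi|\geq-C|\phi|-|f|$, so $\phi$ is bounded by Moser iteration. Testing the equation with $\chi^2\phi$ gives $\int\chi^2|\psi|^2\leq C_f\int(\chi^2+|\nabla\chi|^2)$ for $\chi\in\Alg$. Outside the support of $f$ we have $D\psi=-\rmi\psi$. By \eqref{E:mean}, there is therefore $\tau_0$ with $|\psi|\leq\tau_0/\ell$ on $\Ball_{2s_0}(x_0)$.

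Let $\alpha$ be large, and suppose that for some $\tau\leq\tau_0$ and $s\leq2s_0$,
\[
|\psi|\leq\max\{\tau/\ell,\ \alpha\ell^{-1/4}\}\quad\text{on }\Ball_s(x_0).
\]
Let $z\in\Ball_{s'}(x_0)\cap R$, where $s':=s-\Lambda(\tau/\alpha)^{4/3}$, and put $t:=\ell(z)$. If the first term of the maximum is the larger one at $z$, then $t\leq(\tau/\alpha)^{4/3}$. In this case $\Ball_{\Lambda t}(z)$ avoids the support of $f$, and Proposition~\ref{P:improve} applies to $t\psi/\tau$. So the bound holds on $\Ball_{s'}(x_0)$ with $\tau/2$ in place of $\tau$. For large $\alpha$, the total loss of radius under iteration is less than $s_0$. This proves \eqref{E:quarter}.

Now let $\chi\in\Alg$ be real and supported in $\Ball_{s_0}(x_0)$, and let $\psi,\psi'\in\mathscr E$. Since $\chi_\tau\chi\psi\in\Dmin$, we have $\omega(\chi_\tau\chi\psi,\psi')=0$. By \eqref{E:quarter} and Lemma~\ref{L:blow},
\[
|\omega(\chi\psi,\psi')|\leq\liminf_{\tau\to0}\int|\chi||\nabla\chi_\tau||\psi||\psi'|\leq\liminf_{\tau\to0}C\tau^{-3/2+7/4}=0 .
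\]
By \eqref{E:crit}, $\chi\,\mathscr E\subset\Dmin$. For any $\psi'\in\Dmax$ it follows that $\omega(\mathscr E,\chi\psi')=\omega(\chi\mathscr E,\psi')=0$. So $\chi\psi'\in\Dmin$, again by \eqref{E:crit}. This contradicts $x_0\in\Sigma$, and hence $\Sigma=\emptyset$.
\end{proof}

\section{Obstructions to lower Ricci bounds}\label{S:top}

\subsection{The fundamental class}
We retain the assumptions on $M$ from Section~\ref{S:Dirac}.

\begin{theorem}\label{T:twisted}
Let $W\subset M$ be a compact connected submanifold of codimension zero with locally flat, possibly empty, boundary. Let $E$ be a real vector bundle over $W$ such that $w_1$ and $w_2$ of $TW\oplus E$ vanish. Then $TW\oplus E$ is $\KO$-orientable.
\end{theorem}

\begin{proof}
Let $V$ be the interior of $W$, and extend $E$ over a collar. Choose $w\in\Alg$ with $w\geq0$ and $V=\{w>0\}$. Consider $D_w:=wDw$ on compactly supported smooth sections over $R\cap V$.

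Let $\zeta$ be a smooth function equal to $0$ near $0$ and to $1$ on $[1,\infty)$. The commutator of $D_w$ with $\zeta(w/\tau)$ has norm $O(\tau)$. So every $\psi$ in the domain of $D_w^*$ is the graph limit of $\zeta(w/\tau)\psi$ as $\tau\to0$. These sections lie in $\Dmin$ by Theorem~\ref{T:esa}. Hence $D_w$ is essentially self-adjoint.

The embedding $\Dmin\subset L^2$ is compact. This follows from Rellich's theorem on compact subsets of $R\cap V$, together with the Sobolev inequality and the finiteness of the volume. By Theorem~\ref{T:esa}, $D_w$ therefore has locally compact resolvent over $V$. Its graded commutators with compactly supported sections of the Clifford bundle $\Cl(E)$ with coefficients in $\Alg$ are bounded. Such sections are dense in $\mathrm C_0(V,\Cl(E))$. By \cite{BJ}, the real $\Cl_{d+n}$-linear operator $D_w$ defines a class in
\[
\mathrm{KKO}\big(\mathrm C_0(V,\Cl(E)),\Cl_{d+n}\big)\cong\KO^{\mathrm{lf}}_{d+n}(E|_V).
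\]
The right side is the locally finite $\KO$-homology of the total space, and the identification is Kasparov's Thom isomorphism \cite{Ka}.

Restrict this class to the part of $E$ over a small coordinate ball in $R\cap V$. There $D_w$ has a positive multiple of the Dirac symbol, so the restriction is the usual generator of $\KO^{\mathrm{lf}}_{d+n}(\R^{d+n})\cong\Z$, see \cite[Chs.~10--11]{HR}. Since the manifold $E|_V$ is connected, the class restricts to a generator at every point. By Atiyah duality, such a fundamental class corresponds to a Thom class of the stable inverse of $TW\oplus E$ \cite[Ch.~V]{Ru}. Hence $TW\oplus E$ is $\KO$-orientable as well.
\end{proof}

\subsection{Bundles without $\KO$-orientation}
The remaining arguments are classical homotopy theory. We use the following facts, see \cite[Essay V and Annex C]{KS} and \cite{Br}:
\[
\pi_4(\mathrm B\Top)\cong\Z\oplus\Z/2,\qquad\pi_5(\mathrm B\Top)=0,\qquad\pi_8(\mathrm B\PL)\cong\Z\oplus\Z/4 .
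\]
The kernel of $\ks$ on the first group is $\pi_4(\mathrm{BO})\cong\Z$. Thus $\ks$ detects the element of order two, and $\pi_4(\mathrm{BO})$ is a direct summand. The groups $\pi_4(\mathrm G/\Top)$ and $\pi_8(\mathrm G/\PL)$ are infinite cyclic and inject into $\pi_4(\mathrm B\Top)$ and $\pi_8(\mathrm B\PL)$. Hence nonzero torsion elements of these two groups define nontrivial stable spherical fibrations.

\begin{lemma}\label{L:Moore}
Let $j\in\{1,2\}$ and $P_j:=S^{4j}\cup_2e^{4j+1}$. A stable spherical fibration over $P_j$ which is nontrivial over $S^{4j}$ is not $\KO$-orientable.
\end{lemma}

\begin{proof}
The Thom spectrum over $S^{4j}$ is $S^0\cup_\alpha e^{4j}$ with $0\neq\alpha\in\pi^{\mathrm s}_{4j-1}$. Since $P_j$ is rationally acyclic, a Thom class over $P_j$ would have its Pontryagin character concentrated in degree zero. Restricting to $S^{4j}$, we would find that the real $e$-invariant of $\alpha$ vanishes. But this invariant is injective on $\pi_3^{\mathrm s}$ and $\pi_7^{\mathrm s}$ \cite{Ad}.
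\end{proof}

Let $\beta$ denote the Bockstein homomorphism from $\Z/2$ to $\Z$ coefficients. Its reduction modulo $2$ is $\Sq^1$.

\begin{lemma}\label{L:Sq}
If a stable topological spin bundle $\nu$ over a finite complex $X$ is $\KO$-orientable, then $\Sq^1\ks(\nu)=0$.
\end{lemma}

\begin{proof}
The classifying space $B$ of stable topological spin bundles is $3$-connected. By the Hurewicz theorem, $H_4(B;\Z)\cong\Z\oplus\Z/2$ and $H_5(B;\Z)=0$. So $H^5(B;\Z)\cong\Z/2$, generated by $\beta\ks$.

Consider the Atiyah--Hirzebruch spectral sequence for the $\KO$-cohomology of the universal Thom spectrum. The integral Thom class $U$ survives to the fifth page, and $d_5U\in H^5(B;\Z)$. The torsion element of $\pi_4(B)$ extends over $P_1$, where $d_5$ is the only possible differential on $U$. By Lemma~\ref{L:Moore} it is nonzero there. Hence $d_5U=\beta\ks$.

Over $X$, the Thom class is a permanent cycle, and the spectral sequence is isomorphic to that of $X$ itself. By naturality, $\beta\ks(\nu)$ vanishes in $E_5^{5,-4}$. The only earlier differentials into this position are $d_3=\beta\Sq^2$ on $H^2(X;\Z/2)$ and $d_4$ on $H^1(X;\Z/2)$. The latter is zero, because these classes are represented by real line bundles. Thus $\beta\ks(\nu)=\beta(x^2)$ for some $x\in H^2(X;\Z/2)$. Reducing modulo $2$ gives $\Sq^1\ks(\nu)=\Sq^1(x^2)=0$.
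\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:ks}]
Put $W:=M$ if $d=5$. Otherwise let $W$ be the union of the handles of index at most $5$ in a handle decomposition of $M$ \cite[Essay III]{KS}. Then $W$ has the homotopy type of a finite $5$-complex, and $H^5(M;\Z/2)\to H^5(W;\Z/2)$ is injective.

Let $E_1$ be the orientation line bundle of $W$. The only obstruction to realizing $w_2(TW\oplus E_1)$ as $w_2$ of an oriented vector bundle $E_2$ lies in $H^5(W;\pi_4(\mathrm{BO}))$. Its image in $H^5(W;\pi_4(\mathrm B\Top))$ vanishes, since the class is realized by an oriented topological bundle. The coefficient map is split injective, so $E_2$ exists. By Theorem~\ref{T:twisted}, $TW\oplus E_1\oplus E_2$ is $\KO$-orientable. Adding vector bundles does not change $\ks$, so Lemma~\ref{L:Sq} gives $\Sq^1\ks(M)=0$.

The class $\beta\ks(M)$ is thus divisible by $2$, and its order is at most $2$. The torsion of $H^5(M;\Z)$ is that of $H_4(M;\Z)$. If this group has no element of order $4$, which is automatic for $d=5$, then $\beta\ks(M)=0$. In that case $\ks(M)$ lifts to an integral class. Through the Poincar\'e sphere it then lifts to a class with coefficients in the homology cobordism group of homology $3$-spheres. By \cite{GS80}, $M$ is triangulable.
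\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Galewski and Stern \cite{GS79} constructed a closed $5$-manifold $N$ with $\Sq^1\ks(N)\neq0$. The same class is nonzero for the product of $N$ with a torus of dimension $d-5$. This manifold has a Lipschitz structure \cite{Su79}. We conclude by Theorem~\ref{T:ks} and Proposition~\ref{P:LR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:KO}]
The first assertion is Theorem~\ref{T:twisted} with $W=M$ and $E=0$.

For the second, extend the element of order two in $\pi_8(\mathrm B\PL)$ to a stable PL bundle $\nu$ over $P_2$. By Lemma~\ref{L:Moore}, it is not $\KO$-orientable. For $d\geq18$ there is a compact PL manifold $T$ of dimension $d+1$ which is a thickening of $P_2$ and has stable tangent bundle $\nu$ \cite{Wa}. By general position, the inclusion of $P_2$ can be deformed off the $9$-dimensional spine, and hence into $\partial T$. So $\partial T$ is a closed PL spin manifold which is not $\KO$-orientable. Both properties are homotopy invariants of closed manifolds, and the first assertion completes the proof.
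\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ad} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).
\bibitem{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem{BJ} S. Baaj, P. Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $C^*$-modules hilbertiens}, C. R. Acad. Sci. Paris 296 (1983).
\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem{BR} M. Braun, C. Rigoni, \emph{Heat kernel bounds and Ricci curvature for Lipschitz manifolds}, arXiv preprint (2021).
\bibitem{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
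\bibitem{Br} G. Brumfiel, \emph{On the homotopy groups of $\mathrm{BPL}$ and $\mathrm{PL/O}$}, Ann. of Math. 88 (1968).
\bibitem{CGH} D. Calderbank, P. Gauduchon, M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).
\bibitem{CM} F. Cavalletti, E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).
\bibitem{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{Ch} A.~W. Chou, \emph{The Dirac operator on spaces with conical singularities and positive scalar curvatures}, Trans. Amer. Math. Soc. 289 (1985).
\bibitem{CS} T. Coulhon, L. Saloff-Coste, \emph{Vari\'et\'es riemanniennes isom\'etriques \`a l'infini}, Rev. Mat. Iberoam. 11 (1995).
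\bibitem{DG16} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).
\bibitem{DG18} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{EK} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).
\bibitem{ERST} M. Erbar, C. Rigoni, K.-T. Sturm, L. Tamanini, \emph{Tamed spaces -- Dirichlet spaces with distribution-valued Ricci bounds}, J. Math. Pures Appl. 161 (2022).
\bibitem{GS79} D. Galewski, R. Stern, \emph{A universal $5$-manifold with respect to simplicial triangulations}, in: Geometric Topology, Academic Press, 1979.
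\bibitem{GS80} D. Galewski, R. Stern, \emph{Classification of simplicial triangulations of topological manifolds}, Ann. of Math. 111 (1980).
\bibitem{GQ} J. Ge, C. Qian, \emph{Collapse to nonsmoothable manifolds under lower sectional and positive Ricci curvature bounds}, arXiv:2610.05117.
\bibitem{Gi} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{HR} N. Higson, J. Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.
\bibitem{Ho} S. Honda, \emph{New differential operator and noncollapsed RCD spaces}, Geom. Topol. 24 (2020).
\bibitem{HP} S. Honda, Y. Peng, \emph{A note on the topological stability theorem from RCD spaces to Riemannian manifolds}, arXiv:2202.06500.
\bibitem{HZ} S. Honda, R. Zhang, \emph{Regularity and structure of spaces with synthetic Ricci bounds and positive injectivity radius}, arXiv:2608.16021.
\bibitem{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
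\bibitem{KM} V. Kapovitch, A. Mondino, \emph{On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).
\bibitem{Ka} G. Kasparov, \emph{The operator $K$-functor and extensions of $C^*$-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
\bibitem{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.
\bibitem{KL} B. Kleiner, J. Lott, \emph{Locally collapsed $3$-manifolds}, Ast\'erisque 365 (2014).
\bibitem{LM} H.~B. Lawson, M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.
\bibitem{Ma} C. Manolescu, \emph{$\mathrm{Pin}(2)$-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
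\bibitem{OAI} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces}, preprint (2026), github.com/openai/math.
\bibitem{Ru} Yu. Rudyak, \emph{On Thom spectra, orientability, and cobordism}, Springer, 1998.
\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. III}, J. Math. Pures Appl. 75 (1996).
\bibitem{Su79} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in: Geometric Topology, Academic Press, 1979.
\bibitem{Su99} D. Sullivan, \emph{On the foundation of geometry, analysis, and the differentiable structure for manifolds}, in: Topics in Low-Dimensional Topology, World Scientific, 1999.
\bibitem{Te} N. Teleman, \emph{The index of signature operators on Lipschitz manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem{Wa} C.~T.~C. Wall, \emph{Classification problems in differential topology. IV. Thickenings}, Topology 5 (1966).
\end{thebibliography}
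\end{document}
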